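\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}

\begin{document}

\title[The divisor problem for binary quartic forms]{The second main term in the divisor problem for binary quartic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the sum of the divisor function over the values of an irreducible binary quartic form in a box of side $X$ equals $AX^2\log X+BX^2$, with an error smaller than $X^2$ by a power of $\log X$. Daniel \cite{Da} found the first term, with an error that hides the second. We recover the second term from a mean square estimate for the second differences of the counting function of divisors. As an application, we obtain the Hardy--Littlewood formula for the equation $uw=F(a,b)$.
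\end{abstract}

\maketitle

\section{Introduction}

We first introduce the constants that appear in our results.

\begin{definition}\label{def:c}
Let $F\in\Z[a,b]$ be an irreducible form of degree four with coprime coefficients. For $d\ge1$ put
$$g(d)=d^{-2}\,\#\{v\in(\Z/d\Z)^2:\;F(v)\equiv0 \bmod d\}.$$
The numbers $c_0>0$ and $c_1$ are defined by
$$\sum_{d\le y}g(d)=c_0\log y+c_1+o(1),\qquad y\to\infty.$$
\end{definition}

Their existence is checked in Lemma \ref{lem:H}. We fix $F$ and a semialgebraic set $\cB\subset[-1,1]^2$, whose area we denote by $|\cB|$. Sums over $v$ run through the nonzero elements of $\Z^2$, and $|v|$ is the supremum norm. As usual, $\tau(n)$ is the number of positive divisors of $n$ and $\omega(n)$ is the number of its distinct prime factors.

\begin{theorem}\label{thm:1}
For $X\ge3$ and each $\epsilon>0$ we have
\begin{multline}\label{eq:main}
\sum_{v\in X\cB}\tau(|F(v)|)=4c_0|\cB|\,X^2\log X+\Big(2c_1|\cB|+c_0\int_{\cB}\log|F|\Big)X^2\\
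+O_\epsilon\big(X^2(\log X)^{-\frac1{100}+\epsilon}\big).
\end{multline}
\end{theorem}

All implicit constants may depend on $F$ and $\cB$. We write $A\lessapprox B$ if $A\lesssim_\epsilon(\log X)^\epsilon B$ for every $\epsilon>0$. In particular, any fixed power of $\log\log X$ is $\lessapprox1$.

For irreducible cubic forms, both main terms were obtained by Greaves \cite{Gr}, with a power saving in the error. Degree four is the largest degree for which the classical approach gives an asymptotic formula. Daniel \cite{Da} proved that the sum in \eqref{eq:main}, taken over a square, equals
\begin{equation}\label{eq:Daniel}
4c_0|\cB|\,X^2\log X+O(X^2\log\log X).
\end{equation}
To our knowledge, the term of order $X^2$ has not been established for any irreducible quartic form.

The source of the error in \eqref{eq:Daniel} is easy to describe. Write
$$N(n,y)=\#\{d\mid n:\;d\le y\}.$$
The hyperbola method asks for the average of $N(|F(v)|,y)$ with $y\sim X^2$. The vectors $v$ with $d\mid F(v)$ lie on a few lattices of determinant about $d$, and these can be counted only when $d$ is somewhat smaller than $X^2$. When $d\sim X^2$, a typical lattice has boundedly many points in the box, so its error term is as large as its main term. Each dyadic range of $d$ contributes about $X^2$. Thus \eqref{eq:main} requires an asymptotic formula in all the ranges, including the last one. This is provided by our next result.

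\begin{theorem}[Divisors up to the square root]\label{thm:2}
Fix $\theta>0$ and $0\le\sigma\le1$, and let $y(v)=\theta X^2|F(v/X)|^\sigma$. Then
$$\Big|\sum_{v\in X\cB}N\big(|F(v)|,y(v)\big)-\int_{X\cB}\big(c_0\log y(v)+c_1\big)\,dv\Big|\lessapprox_{\theta} X^2(\log X)^{-\frac1{100}}.$$
\end{theorem}

We do not count lattice points in the critical range. Instead, we show that on average over $n=|F(v)|$ the number $N(n,y)$ can be predicted from smaller divisors by linear extrapolation in $\log y$:
\begin{equation}\label{eq:extra}
N(n,y)\approx 2N(n,y/W)-N(n,y/W^2).
\end{equation}
Here $W$ is a small power of $\log X$. The error in \eqref{eq:extra} is controlled by the second of the two quantities
$$\Delta(n)=\sup_{t\in\R}\big(N(n,e^{t})-N(n,e^{t-1})\big),$$
$$\Delta^*(n)=\sup_{t\in\R}\big|N(n,e^{t})-2N(n,e^{t-1})+N(n,e^{t-2})\big|.$$
The first one is the function of Erd\H{o}s and Hooley \cite{Ho79}.

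\begin{theorem}[Mean square of the second difference]\label{thm:3}
For $X\ge2$ we have
\begin{equation}\label{eq:D1}
\sum_{|v|\le X}\Delta(|F(v)|)\lessapprox X^2
\end{equation}
and
\begin{equation}\label{eq:D2}
\sum_{|v|\le X}\Delta^*(|F(v)|)^2\lessapprox X^2.
\end{equation}
\end{theorem}

Estimates like \eqref{eq:D1} are known, see \cite{HT} and \cite{BT3}, and we include it because it comes out of the same proof. The new input is \eqref{eq:D2}. It depends on cancellation: since $\Delta(n)\ge\tau(n)/(1+\log n)$, the mean square of $\Delta$ over the integers up to $x$ is already $\gtrsim\log x$. In our argument this cancellation takes a simple form. The Fourier transform of the Haar function vanishes at the origin, and this removes the pole of a Dedekind zeta function.

The error in \eqref{eq:extra} vanishes unless $n$ has a divisor close to $\sqrt n$, and such $n$ are rare. A second moment bound turns this rarity into a saving, by Cauchy--Schwarz.

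The closest earlier work is that of de la Bret\`eche and Tenenbaum \cite{BT2}, \cite{BT3}. They bounded the mean square of the function $\Delta$ twisted by a nonprincipal Dirichlet character. Combining this with the rarity of divisors near the square root, they summed the number of representations as two squares over the values of a quartic form. That combination goes back to Hooley \cite{Ho57}. In the divisor problem there is no character, and we create the oscillation through \eqref{eq:extra}. Our passage from $L^1$ to $L^q$ norms is a version of the moment method of Hall and Tenenbaum \cite[Chapter 7]{HT}, organized by the largest prime factor as in \cite{KT}. A related endpoint problem, the pair correlation of $\alpha n^2$, was recently solved by Hille \cite{Hi} with different tools.

Section \ref{sec:2} contains the application to $uw=F(a,b)$, and Section \ref{sec:3} collects the arithmetic input. Theorem \ref{thm:3} is proved in Section \ref{sec:4}. Theorems \ref{thm:2} and \ref{thm:1} are deduced from it in Section \ref{sec:5}. In Section \ref{sec:6} we apply the same argument to shifted primes.

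\section{An application to the equation $uw=F(a,b)$}\label{sec:2}

Let $M(X)$ be the number of integer solutions of
$$uw=F(a,b)\ne0,\qquad |a|,|b|\le X,\qquad |u|,|w|\le X^2.$$
Here the critical range of divisors carries the entire main term.

\begin{theorem}\label{thm:4}
Let $\cB=\{v\in[-1,1]^2:\;|F(v)|\le1\}$. Then
$$\Big|M(X)-2c_0X^2\int_\cB\log\frac1{|F|}\Big|\lessapprox X^2(\log X)^{-\frac1{100}}.$$
\end{theorem}

\begin{proof}
Only $v=(a,b)\in X\cB$ contribute. For such $v$ let $n=|F(v)|$, so that $n\le X^4$. The number of pairs $(u,w)$ is twice the number of divisors of $n$ in $[n/X^2,X^2]$. By the symmetry $d\mapsto n/d$, exactly $\tau(n)-N(n,X^2)$ divisors are smaller than $n/X^2$. Hence
$$M(X)=2\sum_{v\in X\cB}\big(2N(|F(v)|,X^2)-\tau(|F(v)|)\big).$$
Apply Theorem \ref{thm:2} with $\theta=1$, $\sigma=0$, together with Theorem \ref{thm:1}. The terms involving $\log X$ and $c_1$ cancel.
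\end{proof}

\begin{remark}
This is the Hardy--Littlewood prediction. The real density of solutions is $2\int_\cB\log(1/|F|)$. The $p$-adic density is $(1-\frac1p)\sum_{k\ge0}g(p^k)$, and the product of these over the primes, in increasing order, is $c_0$.
\end{remark}

\section{Preliminaries}\label{sec:3}

Let $K$ be the quartic field generated by a root of $F(x,1)$, and let $\rho_K(p)$ be the number of ideals of norm $p$ in $K$. We use three classical facts, valid for any number field. The first is the estimate of Mertens
\begin{equation}\label{eq:Mertens}
\sum_{p\le y}\frac{\rho_K(p)}p=\log\log y+C_K+o(1).
\end{equation}
The second, uniform in $y\ge2$ and $\xi\in\R$, is
\begin{equation}\label{eq:Euler}
\sum_{p\le y}\frac{\rho_K(p)\cos(\xi\log p)}p=\log\Big|\zeta_K\Big(1+\frac1{\log y}+i\xi\Big)\Big|+O(1).
\end{equation}
The third is
\begin{equation}\label{eq:zeta}
|\zeta_K(\beta+i\xi)|\lesssim|\xi|^{-1}+\log(2+|\xi|),\qquad \beta>1.
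\end{equation}

\subsection{Lattices and local densities}

Let $\cZ(m)$ be the set of zeros of $F$ in $\mathbb P^1(\Z/m\Z)$, and put $\rho(m)=\#\cZ(m)$. The functions $\rho$ and $g$ are multiplicative. As $F$ has nonzero discriminant, Hensel's lemma gives $\rho(p^k)\lesssim1$ uniformly in $p$ and $k$. Also, $\rho(p)=\rho_K(p)$ for all but finitely many $p$. Since $p^2g(p)=(p-1)\rho(p)+1$, we have
\begin{equation}\label{eq:gp}
g(p)=\frac{\rho_K(p)}p+O(p^{-2}).
\end{equation}

To $z=[z_1:z_2]\in\cZ(m)$ we attach the lattice of determinant $m$
$$\Lambda(m,z)=\{(a,b)\in\Z^2:\;m\mid az_2-bz_1\}.$$
When $m'\mid m$, we write $\Lambda(m',z)$ for the lattice attached to the reduction of $z$ modulo $m'$. Suppose no prime factor of $m$ divides both coordinates of $v$. Then $m\mid F(v)$ if and only if $v$ lies in one of the lattices $\Lambda(m,z)$, and this lattice is unique. The next lemma takes care of the remaining vectors.

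\begin{lemma}\label{lem:dec}
There are a constant $C$ and integers $c(d,e,m,z)$, of absolute value at most $C^{\omega(e)}$, such that for all $d\ge1$ and $v\in\Z^2$
\begin{equation}\label{eq:dec}
1_{d\mid F(v)}=\sum_{\substack{e,m\ge1\\ em\mid d,\ d\mid e^4m}}\ \sum_{z\in\cZ(m)}c(d,e,m,z)\,1_{e\Lambda(m,z)}(v).
\end{equation}
Moreover,
\begin{equation}\label{eq:gpk}
g(p^k)\lesssim\min(p^{-2},p^{-k/2}),\qquad k\ge2.
\end{equation}
\end{lemma}

\begin{proof}
Write $v=p^jv'$ with $v'\notin p\Z^2$. Then $p^k\mid F(v)$ if and only if $4j\ge k$, or $4j<k$ and $p^{k-4j}\mid F(v')$. Also, $\Lambda(p^i,z)\cap p\Z^2=p\Lambda(p^{i-1},z)$ for $i\ge1$. So the indicator function of $p^k\mid F(v)$ equals
\begin{equation}\label{eq:local}
1_{p^{\lceil k/4\rceil}\Z^2}+\sum_{0\le j<k/4}\ \sum_{z\in\cZ(p^{k-4j})}\Big(1_{p^j\Lambda(p^{k-4j},z)}-1_{p^{j+1}\Lambda(p^{k-4j-1},z)}\Big).
\end{equation}
Each lattice here has the form $e\Lambda(m,z)$ with $em\mid p^k$ and $p^k\mid e^4m$. Its total coefficient is $1$ if $e=1$, and $O(1)$ otherwise. Multiplying these identities over the prime powers $p^k\,\|\,d$ gives \eqref{eq:dec}, by the Chinese remainder theorem.

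Taking densities in \eqref{eq:local} and dropping the negative terms gives
$$g(p^k)\lesssim p^{-2\lceil k/4\rceil}+\sum_{0\le j<k/4}p^{2j-k},$$
which implies \eqref{eq:gpk}.
\end{proof}

\begin{lemma}\label{lem:H}
There are $c_0>0$ and $c_1\in\R$ such that for all $y>0$
$$H(y):=\sum_{d\le y}g(d)=c_0\log y+c_1+O(y^{-1/5}).$$
\end{lemma}

\begin{proof}
By \eqref{eq:gp} and \eqref{eq:gpk},
$$\sum_dg(d)d^{-s}=\zeta_K(1+s)E(s),$$
where $E(s)=\sum_eE_ee^{-s}$ converges absolutely for $\operatorname{Re}s>-\frac14$. Its Euler factors at $s=0$ are positive, so $E(0)>0$.

By Weber's theorem, $K$ has $\kappa y+O(y^{3/4})$ ideals of norm at most $y$, with $\kappa>0$. Partial summation shows that the sum of the reciprocals of their norms is $\kappa\log y+\kappa'+O(y^{-1/5})$. This also holds trivially for $0<y<1$. Apply it with $y/e$ in place of $y$, multiply by $E_e$ and sum over all $e\ge1$. The lemma follows, with $c_0=\kappa E(0)$.
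\end{proof}

\subsection{Two upper bounds from the literature}

We write $P^+(n)$ for the largest prime factor of $n$, and $\cS(y)$ for the set of squarefree $n\ge1$ with no prime factor larger than $y$. We call $G:\N\to[0,\infty)$ \emph{admissible} if
$$G(mn)\le\tau(m)^2G(n)\quad\text{whenever }(m,n)=1.$$
For coprime $m,n$ we have $N(mn,y)=\sum_{e\mid m}N(n,y/e)$. Thus $\Delta$ and $(\Delta^*)^2$ are admissible.

The theorem of Nair and Tenenbaum \cite{NT} was extended to binary forms in \cite{BT1}. For our fixed irreducible $F$, it states that for each admissible $G$ and $X\ge2$
$$\sum_{|v|\le X}G(|F(v)|)\lesssim\frac{X^2}{\log X}\sum_{P^+(n)\le X}g(n)G(n).$$
Write $n$ as the product of a squarefree and a squarefull number, coprime to each other. By \eqref{eq:gpk}, the sum of $g(m)\tau(m)^2$ over squarefull $m$ converges. Therefore
\begin{equation}\label{eq:NT}
\sum_{|v|\le X}G(|F(v)|)\lesssim\frac{X^2}{\log X}\sum_{n\in\cS(X)}g(n)G(n).
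\end{equation}

We also use the standard bound \cite[Chapter 0]{HT}
\begin{equation}\label{eq:HR}
\sum_{m\le M}\gamma(m)\lesssim\frac M{\log M}\exp\Big(\sum_{p\le M}\frac{\gamma(p)}p\Big),\qquad M\ge2.
\end{equation}
It holds for every multiplicative $\gamma\ge0$ that is bounded on prime powers.

\section{Proof of Theorem \ref{thm:3}}\label{sec:4}

Because of \eqref{eq:NT}, it suffices to prove the following result. We state it for general weights, as it will be used again in Section \ref{sec:6}.

\begin{theorem}\label{thm:5}
Let $K$ be any number field, and let $g\ge0$ be a multiplicative function satisfying \eqref{eq:gp}. Then for $X\ge2$
$$\sum_{n\in\cS(X)}g(n)\big(\Delta(n)+\Delta^*(n)^2\big)\lessapprox\log X.$$
\end{theorem}

We note that \eqref{eq:Mertens} and \eqref{eq:gp} imply
\begin{equation}\label{eq:tau}
\sum_{n\in\cS(y)}g(n)\tau(n)^s\lesssim(\log y)^{2s},\qquad s\in\{1,2\},\quad y\ge2.
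\end{equation}

Let $\psi$ be a step function supported in $[0,2]$, with $|\psi|\le1$ and total variation at most $4$. Define
$$f_n(t)=\sum_{d\mid n}\psi(t-\log d).$$
Then $f_n$ is supported in $[0,\log n+2]$ and has total variation at most $4\tau(n)$. For primes $p\nmid n$,
\begin{equation}\label{eq:rec}
f_{np}(t)=f_n(t)+f_n(t-\log p).
\end{equation}
The constants in this section are independent of $\psi$.

\subsection{From $L^1$ to $L^q$}

\begin{proposition}\label{prop:Lq}
Let $s\in\{1,2\}$, let $q\ge3$ be an integer and let $X\ge2$. Assume that
\begin{equation}\label{eq:hyp}
\sum_{n\in\cS(y)}g(n)\|f_n\|_1^s\le A(\log y)^{1+s}\qquad\text{for all }2\le y\le X.
\end{equation}
Then
$$\sum_{n\in\cS(X)}g(n)\|f_n\|_q^s\lesssim_{A,q}(\log X)^{1+3/q}.$$
\end{proposition}

\begin{proof}
Put
$$T(y)=\sum_{n\in\cS(y)}g(n)\|f_n\|_q^s.$$
We compare $T(y^2)$ with $T(y)$ for $y_0\le y\le\sqrt X$, where $y_0$ is large in terms of $q$. Write $\ell=\log y$.

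\smallskip
\noindent\emph{Step 1. Adding one prime.} For $a,b\ge0$ we have
$$(a+b)^q\le a^q+b^q+2^q(a^{q-1}b+ab^{q-1}).$$
Hence \eqref{eq:rec} gives $\|f_{np}\|_q^q\le2\|f_n\|_q^q+2^qJ(n,p)$, where
$$J(n,p)=\int|f_n(t)|^{q-1}\big(|f_n(t-\log p)|+|f_n(t+\log p)|\big)\,dt.$$
Since $s/q\le1$, it follows that
$$\|f_{np}\|_q^s\le2^{s/q}\|f_n\|_q^s+4J(n,p)^{s/q}.$$
Let $y<p\le y^2$, and let $p'$ be the prime preceding $p$. The elements of $\cS(p)\setminus\cS(p')$ are the numbers $np$ with $n\in\cS(p')$. Thus
$$T(p)\le\big(1+2^{s/q}g(p)\big)T(p')+4g(p)\sum_{n\in\cS(y^2)}g(n)J(n,p)^{s/q}.$$
Using this for all the primes in $(y,y^2]$ in turn, we find
\begin{equation}\label{eq:block}
T(y^2)\le\Pi\Big(T(y)+4\sum_{n\in\cS(y^2)}g(n)\sum_{y<p\le y^2}g(p)J(n,p)^{s/q}\Big),
\end{equation}
where $\Pi=\prod_{y<p\le y^2}(1+2^{s/q}g(p))$. We have $2^{s/q}\le1+2/q$, and \eqref{eq:Mertens} gives $\sum_{y<p\le y^2}g(p)=\log2+o(1)$. So
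\begin{equation}\label{eq:Pi}
\Pi\le2^{1+2/q+o(1)},\qquad y\to\infty.
\end{equation}

\smallskip
\noindent\emph{Step 2. Averaging over the prime.} Cover $[\ell,2\ell]$ by consecutive intervals of length $1/\ell$. By the Brun--Titchmarsh inequality, the primes with $\log p$ in any one of them satisfy $\sum g(p)\lesssim\ell^{-2}$. On each interval $I$ of length $1/\ell$ we have
$$\sup_I|f_n|\le\ell\int_I|f_n|+\operatorname{Var}_I(f_n).$$
Therefore, uniformly in $t$,
$$\sum_{y<p\le y^2}g(p)|f_n(t\pm\log p)|\lesssim Z_n:=\frac{\|f_n\|_1}\ell+\frac{\tau(n)}{\ell^2}.$$
By H\"older's inequality and the bound $\|f_n\|_1\le\ell Z_n$,
$$\sum_{y<p\le y^2}g(p)J(n,p)\lesssim Z_n\int|f_n|^{q-1}\le Z_n(\ell Z_n)^{\frac1{q-1}}\|f_n\|_q^{\frac{q(q-2)}{q-1}}.$$
The weights $g(p)$ have bounded sum over this range. Another use of H\"older's inequality, followed by Young's inequality, gives for each $\eta>0$
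\begin{align*}
4\sum_{y<p\le y^2}g(p)J(n,p)^{s/q}&\le C\big(\ell^{s/q}Z_n^s\big)^{\frac1{q-1}}\big(\|f_n\|_q^s\big)^{\frac{q-2}{q-1}}\\
&\le\eta\|f_n\|_q^s+C_{\eta,q}\,\ell^{2/q}Z_n^s.
\end{align*}

\smallskip
\noindent\emph{Step 3. Iteration.} By \eqref{eq:hyp} and \eqref{eq:tau} we have $\sum_{n\in\cS(y^2)}g(n)Z_n^s\lesssim_A\ell$. So \eqref{eq:block} becomes
$$T(y^2)\le\Pi\big(T(y)+\eta T(y^2)+C_{A,\eta,q}\,\ell^{1+2/q}\big).$$
By \eqref{eq:Pi}, we may fix $\eta$ and $y_0$, depending on $q$, so that $\eta\Pi<\frac12$ and $\Pi/(1-\eta\Pi)\le2^{1+3/q}$. The function $U(y)=T(y)(\log y)^{-1-3/q}$ then satisfies
$$U(y^2)\le U(y)+C_{A,q}(\log y)^{-1/q},\qquad y_0\le y\le\sqrt X.$$
Apply this with $y=X^{1/2},X^{1/4},\ldots$, for as long as $y\ge y_0$. The added terms form a geometric progression with sum $O_{A,q}(1)$. Finally, $U(y)\lesssim_q1$ for $2\le y\le y_0^2$, because $\|f_n\|_q\le2\tau(n)$. Hence $U(X)\lesssim_{A,q}1$.
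\end{proof}

\subsection{The $L^1$ estimate for the Haar function}

For $\psi=1_{[0,1)}$, the hypothesis \eqref{eq:hyp} with $s=2$ fails by a factor of $\log y$. For the Haar function this factor disappears.

\begin{proposition}\label{prop:Haar}
Let $\psi=1_{[0,1)}-1_{[1,2)}$. Then for $y\ge2$
$$\sum_{n\in\cS(y)}g(n)\|f_n\|_1^2\lesssim(\log y)^3.$$
\end{proposition}

\begin{proof}
Let $\ell=\log y$. The support of $f_n$ has length at most $\log n+2\lesssim\ell n^{1/\ell}$. By Cauchy--Schwarz and Plancherel's theorem, for squarefree $n$
$$\|f_n\|_1^2\lesssim\ell\,n^{1/\ell}\int_\R|\widehat\psi(\xi)|^2\prod_{p\mid n}|1+p^{i\xi}|^2\,d\xi,$$
where
$$\widehat\psi(\xi)=\int\psi(t)e^{-i\xi t}\,dt=\frac{(1-e^{-i\xi})^2}{i\xi}.$$
We have $|1+p^{i\xi}|^2=2+2\cos(\xi\log p)$ and $\sum_{p\le y}g(p)(p^{1/\ell}-1)\lesssim1$. So \eqref{eq:gp}, \eqref{eq:Mertens} and \eqref{eq:Euler} give
\begin{align*}
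\sum_{n\in\cS(y)}g(n)n^{1/\ell}\prod_{p\mid n}|1+p^{i\xi}|^2&\le\exp\Big(\sum_{p\le y}g(p)p^{1/\ell}\big(2+2\cos(\xi\log p)\big)\Big)\\
&\lesssim\ell^2\,|\zeta_K(1+1/\ell+i\xi)|^2.
\end{align*}
Since $|\widehat\psi(\xi)|\lesssim\min(|\xi|,|\xi|^{-1})$, the bound \eqref{eq:zeta} shows that
$$\int_\R|\widehat\psi(\xi)|^2\,|\zeta_K(1+1/\ell+i\xi)|^2\,d\xi\lesssim1,$$
uniformly in $\ell$. The proposition follows.
\end{proof}

\subsection{From $L^q$ to $L^\infty$}

We now prove Theorem \ref{thm:5}. We may assume that $X\ge3$. For $0<\delta\le1$ let
$$\Delta_\delta(n)=\sup_t\big(N(n,e^t)-N(n,e^{t-\delta})\big),$$
and let $f_n^\delta$ be the function $f_n$ built from $\psi=1_{[0,2\delta)}$. If the supremum is attained at $t_0$, then $f_n^\delta\ge\Delta_\delta(n)$ on $[t_0,t_0+\delta]$. Hence
\begin{equation}\label{eq:sup1}
\Delta_\delta(n)\le\delta^{-1/q}\|f_n^\delta\|_q.
\end{equation}
Note also that $\|f_n^\delta\|_1=2\delta\tau(n)$.

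First take $\delta=1$. By \eqref{eq:tau}, the hypothesis \eqref{eq:hyp} holds with $s=1$. Proposition \ref{prop:Lq} and \eqref{eq:sup1} give
$$\sum_{n\in\cS(X)}g(n)\Delta(n)\lesssim_q(\log X)^{1+3/q}.$$

Next take $\delta=1/\log X$, and let $f_n^*$ be built from the Haar function, so that
$$f_n^*(t)=N(n,e^t)-2N(n,e^{t-1})+N(n,e^{t-2}).$$
When $0\le t'-t\le\delta$ we have $|f_n^*(t)-f_n^*(t')|\le4\Delta_\delta(n)$. Averaging over $t'$ and using \eqref{eq:sup1}, we get
$$\Delta^*(n)\le\delta^{-1/q}\big(\|f_n^*\|_q+4\|f_n^\delta\|_q\big).$$
Both functions satisfy \eqref{eq:hyp} with $s=2$ and $A\lesssim1$. For $f_n^*$ this is Proposition \ref{prop:Haar}. For $f_n^\delta$ it follows from \eqref{eq:tau}, since $\delta\log y\le1$ when $y\le X$. Proposition \ref{prop:Lq} now gives
$$\sum_{n\in\cS(X)}g(n)\Delta^*(n)^2\lesssim_q(\log X)^{1+5/q}.$$
As $q$ is arbitrary, Theorem \ref{thm:5} is proved, and with it Theorem \ref{thm:3}.

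\section{Proof of Theorems \ref{thm:2} and \ref{thm:1}}\label{sec:5}

We need two more estimates. The first evaluates the right side of \eqref{eq:extra}. The second shows that the two sides of \eqref{eq:extra} are usually equal.

For $t\ge0$ let
$$\cR_t=\{v\in X\cB:\;|F(v)|\ge t\}.$$
The following result is proved by Daniel's method \cite{Da}. We use \eqref{eq:D1} in place of a bound for $\tau$, since we cannot afford to lose a large power of the logarithm; compare \cite{BT3}.

\begin{proposition}[Level of distribution]\label{prop:level}
For $X,D\ge2$ and $\epsilon>0$,
$$\sum_{d\le D}\sup_{t\ge0}\Big|\sum_{v\in\cR_t}1_{d\mid F(v)}-g(d)|\cR_t|\Big|\lesssim_\epsilon X\sqrt D\,(\log D)^\epsilon.$$
\end{proposition}

\begin{proof}
Let $\Lambda\subset\Z^2$ be a lattice whose shortest nonzero vector has norm $\lambda$. We claim that
\begin{equation}\label{eq:count}
\#\big((\Lambda\setminus\{0\})\cap\cR_t\big)=\frac{|\cR_t|}{\det\Lambda}+O\Big(\frac X\lambda\Big).
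\end{equation}
If $\lambda>X$, the left side vanishes and the claim follows from $\det\Lambda\gtrsim\lambda^2$. If $\lambda\le X$, apply the linear map that sends a reduced basis of $\Lambda$ to the standard basis. The image of $\cR_t$ is a semialgebraic set of bounded complexity and of diameter $O(X/\lambda)$. By Davenport's lemma \cite{Dav}, its area and its number of integer points differ by $O(X/\lambda)$.

Let $\lambda(m,z)$ be the norm of a shortest nonzero vector in $\Lambda(m,z)$. We next show that for $M\ge1$
\begin{equation}\label{eq:short}
\sum_{M\le m<2M}\ \sum_{z\in\cZ(m)}\frac1{\lambda(m,z)}\lesssim_\epsilon\sqrt M(\log2M)^\epsilon.
\end{equation}
Write a shortest vector as $jw$, with $j\ge1$ and $w$ primitive in $\Z^2$. Minkowski's theorem gives $j|w|\le\sqrt{2M}$. By minimality, $j$ is the order of $w$ in $\Z^2/\Lambda(m,z)\cong\Z/m\Z$. Hence $j\mid m$ and $w\in\Lambda(m/j,z)$.

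Fix $j$ and $w$. The number $m/j$ is a divisor of $F(w)$ in $[M/j,2M/j)$, so there are at most $\Delta(|F(w)|)$ choices for $m$. The vector $w$ determines $z$ modulo $m/j$, which leaves at most $C^{\omega(j)}$ choices for $z$. The left side of \eqref{eq:short} is therefore at most
$$\sum_{j\ge1}\frac{C^{\omega(j)}}j\sum_{0<|w|\le\sqrt{2M}/j}\frac{\Delta(|F(w)|)}{|w|}\lesssim_\epsilon\sqrt M(\log2M)^\epsilon\sum_{j\ge1}\frac{C^{\omega(j)}}{j^2}.$$
Here we used \eqref{eq:D1} on dyadic ranges of $|w|$. The last series converges, so \eqref{eq:short} holds.

Now apply \eqref{eq:count} to each lattice in \eqref{eq:dec}. Comparing densities in \eqref{eq:dec} shows that the main terms add up to $g(d)|\cR_t|$. A pair $(e,m)$ occurs for at most $\tau(e^4)$ values of $d$, and $d\le D$ forces $m\le D/e$. By \eqref{eq:short}, the total error is
$$\lesssim X\sum_{e\le D}\frac{\tau(e^4)C^{\omega(e)}}e\sum_{m\le D/e}\ \sum_{z\in\cZ(m)}\frac1{\lambda(m,z)}\lesssim_\epsilon X\sqrt D(\log D)^\epsilon\sum_{e\ge1}\frac{\tau(e^4)C^{\omega(e)}}{e^{3/2}}.$$
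This series also converges.
\end{proof}

The next proof follows the argument of Erd\H{o}s \cite{Er} for the multiplication table.

\begin{proposition}[Balanced factorizations are rare]\label{prop:table}
Fix $C_0\ge1$, and let $X\ge3$. The number of $v$ with $|v|\le X$ such that
$$|F(v)|=uu'\quad\text{for some integers }1\le u,u'\le C_0X^2(\log X)^{1/25}$$
is $\lesssim_{C_0}X^2(\log X)^{-1/50}$.
\end{proposition}

\begin{proof}
We may assume that $X$ is large. Put $L=\log\log X$ and $J=(\log X)^{1/50}$, and define
$$\omega_2(n)=\sum_{p^k\|n}\min(k,2).$$
We begin by discarding three sets of vectors.

There are $O(X^2/J)$ vectors whose coordinates have a common factor larger than $J$.

There are $O(X^2(\log X)^{-1/4})$ vectors with $|F(v)|\le X^4/\log X$. Indeed, for each $b$ the integer $a$ must then be within $X(\log X)^{-1/4}$ of a complex root of $F(\cdot,b)$.

The function $G=(5/4)^{\omega_2}$ is admissible, and \eqref{eq:NT} bounds its sum by $O(X^2(\log X)^{1/4})$. So the number of $v$ with $\omega_2(|F(v)|)>\frac54L$ is
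$$\lesssim X^2(\log X)^{\frac14-\frac54\log\frac54}\le X^2(\log X)^{-0.028}.$$

Consider a remaining $v$ that has a factorization as in the statement. Since $\omega(u)+\omega(u')\le\omega_2(uu')$, we may assume that $\omega(u)\le\frac58L$. Write $v=jw$, with $w$ primitive and $j\le J$. Then $m=u/\gcd(u,j^4)$ divides $F(w)$, and
\begin{equation}\label{eq:mrange}
\omega(m)\le\tfrac58L,\qquad X^2(\log X)^{-2}\le m\le C_0X^2(\log X)^{1/25}.
\end{equation}

A lattice of determinant $m$ has $O(Y^2/m+1)$ primitive vectors of norm at most $Y$. Indeed, either all of its vectors of norm at most $Y$ are collinear, or there are $O(Y^2/m)$ of them. The vector $w$ is primitive in one of the $\rho(m)$ lattices $\Lambda(m,z)$. Summing over $j\le J$, we see that the number of remaining $v$ is
\begin{equation}\label{eq:rem}
\lesssim\sum_m\rho(m)\Big(\frac{X^2}m+J\Big),
\end{equation}
where $m$ is subject to \eqref{eq:mrange}.

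For $X\le M\le X^3$, the bound \eqref{eq:HR} gives
\begin{align*}
\sum_{\substack{m\le M\\ \omega(m)\le5L/8}}\rho(m)&\le\Big(\frac85\Big)^{5L/8}\sum_{m\le M}\rho(m)\Big(\frac58\Big)^{\omega(m)}\\
&\lesssim M(\log X)^{\frac58\log\frac85-\frac38}\le M(\log X)^{-0.081}.
\end{align*}
The range in \eqref{eq:mrange} meets $O(L)$ dyadic intervals. So \eqref{eq:rem} is
$$\lesssim_{C_0}X^2\big(L+(\log X)^{3/50}\big)(\log X)^{-0.081}\lesssim X^2(\log X)^{-1/50}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
We may assume that $X$ is large, and we let the constants depend on $\theta$. Put
$$h=\lceil\tfrac1{50}\log\log X\rceil,\qquad W=e^h\sim(\log X)^{1/50}.$$
For $v\in X\cB$, with $n=|F(v)|$ and $y=y(v)$, let
$$R(v)=N(n,y)-2N(n,y/W)+N(n,y/W^2).$$
If $S$ denotes translation by $1$ in the variable $\log y$, then
$$(1-S^h)^2=(1+S+\dots+S^{h-1})^2(1-S)^2.$$
This expresses $R(v)$ as a sum of $h^2$ second differences with unit step. Thus
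\begin{equation}\label{eq:R}
|R(v)|\le h^2\Delta^*(n).
\end{equation}

If $R(v)\ne0$, then $n$ has a divisor $u\in(y/W^2,y]$. In that case $u\lesssim X^2$ and
$$\frac nu<\frac{W^2n}y=\theta^{-1}W^2X^2|F(v/X)|^{1-\sigma}\lesssim X^2(\log X)^{1/25}.$$
By Proposition \ref{prop:table}, there are $O(X^2(\log X)^{-1/50})$ such vectors. Cauchy--Schwarz, \eqref{eq:R} and \eqref{eq:D2} now give
\begin{equation}\label{eq:Rsum}
\sum_{v\in X\cB}|R(v)|\lessapprox X^2(\log X)^{-1/100}.
\end{equation}

It remains to sum $N(n,y/W^i)$ for $i\in\{1,2\}$. Only divisors $d\le D$ occur, for some $D\sim X^2/W$. For each $d$, the condition $y(v)\ge dW^i$ defines a subset of $X\cB$ that is either empty or one of the sets $\cR_t$. We change the order of summation and apply Proposition \ref{prop:level}. This gives
\begin{equation}\label{eq:safe}
\Big|\sum_{v\in X\cB}N\Big(|F(v)|,\frac{y(v)}{W^i}\Big)-\int_{X\cB}H\Big(\frac{y(v)}{W^i}\Big)dv\Big|\lessapprox\frac{X^2}{\sqrt W}\lesssim X^2(\log X)^{-1/100}.
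\end{equation}
By Lemma \ref{lem:H},
$$2H(y/W)-H(y/W^2)=c_0\log y+c_1+O(W^{2/5}y^{-1/5}).$$
The function $|F|^{-1/5}$ is locally integrable, so the last error term integrates over $X\cB$ to $O(W^{2/5}X^{8/5})$. Combining this with \eqref{eq:Rsum} and \eqref{eq:safe} proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
We have $\tau(n)=2N(n,\sqrt n)$ unless $n$ is a square, in which case the two sides differ by $1$. By Proposition \ref{prop:table}, the number $|F(v)|$ is a square for $O(X^2(\log X)^{-1/50})$ vectors $v\in X\cB$. Apply Theorem \ref{thm:2} with $\theta=1$ and $\sigma=\frac12$, so that $y(v)=|F(v)|^{1/2}$. Up to the error allowed in \eqref{eq:main}, our sum equals
$$\int_{X\cB}\big(c_0\log|F(v)|+2c_1\big)\,dv.$$
Since $F(Xv)=X^4F(v)$, this is the main term in \eqref{eq:main}.
\end{proof}

\begin{remark}[What the argument does not give]
We have not optimized the exponent $\frac1{100}$. The saving comes from the rarity of balanced factorizations, which is only logarithmic. So this proof cannot produce a power of $X$ in the error term. It also gives no asymptotic formula for forms of degree five or more, where the missing range of divisors spans a power of $X$.
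\end{remark}

\section{Shifted primes}\label{sec:6}

The same gap occurs in the Titchmarsh divisor problem. There the Bombieri--Vinogradov theorem and the Brun--Titchmarsh inequality leave an error of order $x\log\log x/\log x$. The second main term, of order $x/\log x$, was found by Fouvry \cite{Fo} and by Bombieri, Friedlander and Iwaniec \cite{BFI}, using estimates for sums of Kloosterman sums. Our last result needs no equidistribution beyond the Bombieri--Vinogradov range.

\begin{theorem}\label{thm:6}
Let $w$ be a bounded function on the primes. Assume that for some $B>0$
\begin{equation}\label{eq:BV}
\sum_{d\le\sqrt x(\log x)^{-B}}\ \max_{z\le x}\Big|\sum_{\substack{p\le z\\ p\equiv1\bmod d}}w(p)\Big|\lesssim\frac x{(\log x)^2}.
\end{equation}
Then
$$\Big|\sum_{p\le x}w(p)\tau(p-1)\Big|\lesssim x(\log x)^{-1-\frac1{100}}.$$
\end{theorem}

In particular, let $\mathcal P$ be a set of primes such that $w=1_{\mathcal P}-\kappa$ satisfies \eqref{eq:BV} for some constant $\kappa$. Then the sum of $\tau(p-1)$ over $\mathcal P$ has the same two main terms as the sum over all primes, multiplied by $\kappa$.

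\begin{proof}
Let $x$ be large. Put $L=\log\log x$, $h=\lceil BL\rceil$ and $W=e^h$. Define $R(p)$ as in Section \ref{sec:5}, with $n=p-1$ and $y=\sqrt n$. Changing the order of summation and using \eqref{eq:BV}, we see that the sums of $w(p)N(n,y/W)$ and $w(p)N(n,y/W^2)$ over $p\le x$ are $O(x(\log x)^{-2})$. Also, $p-1$ is a square for at most $\sqrt x$ primes. So it suffices to bound $\sum_{p\le x}|R(p)|$.

For admissible $G$, the result of Nair and Tenenbaum on prime arguments \cite[Theorem 3]{NT} gives
$$\sum_{p\le x}G(p-1)\lesssim\frac{x}{(\log x)^2}\sum_{n\le x}\frac{G(n)}n\lesssim\frac{x}{(\log x)^2}\sum_{n\in\cS(x)}\frac{G(n)}n.$$
Theorem \ref{thm:5} with $K=\Q$ and $g(n)=1/n$, together with \eqref{eq:R}, yields
$$\sum_{p\le x}R(p)^2\lesssim_\epsilon x(\log x)^{-1+\epsilon}.$$

We count the primes with $R(p)\ne0$ as in Proposition \ref{prop:table}. Taking $G=(5/4)^{\omega_2}$ shows that $O(x(\log x)^{-1.028})$ primes have $\omega_2(p-1)>\frac54L$. We discard these, and the primes $p\le x/\log x$. For each remaining $p$ with $R(p)\ne0$, the number $p-1$ has a divisor $u$ with $\omega(u)\le\frac58L$ and $|\log(u/\sqrt x)|\lesssim L$. By Brun--Titchmarsh, and by \eqref{eq:HR} with $\gamma(u)=(5/8)^{\omega(u)}u/\varphi(u)$, the number of these primes is
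$$\lesssim\frac x{\log x}\sum_u\frac1{\varphi(u)}\lesssim xL(\log x)^{-1.081}.$$
Cauchy--Schwarz now gives $\sum_{p\le x}|R(p)|\lesssim_\epsilon x(\log x)^{-1.014+\epsilon}$, which completes the proof.
\end{proof}

\end{document}
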